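# Homomorphisms and isomorphisms of Fourier algebras without norm restrictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ and $H$ be locally compact groups. If $H$ is connected, we prove that every nonzero algebra homomorphism $A(G)\to B(H)$ is induced by an affine or anti-affine map. For arbitrary $G$ and $H$, we prove that every algebra isomorphism $A(G)\to A(H)$ is induced by a map that is affine or anti-affine on an open coset around each point. Hence a connected group is determined by its Fourier algebra as an abstract complex algebra, and any two groups with isomorphic Fourier algebras have isomorphic open subgroups. We assume no amenability, complete boundedness or bound on the norm.

## 1. Introduction

What does the algebra $A(G)$, without its exact norm or its operator space structure, know about $G$? Forrest and Runde [FR] showed that it is amenable exactly when $G$ is virtually abelian. Lee, Ludwig, Samei and Spronk [LLSS] showed that, for a Lie group, it is weakly amenable exactly when the identity component $G_e$ is abelian. A preprint of Losert extends this to all locally compact groups (see [Ch]). Thus the algebra knows whether $G_e$ is abelian. We show that it knows $G_e$ itself, and more.

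We obtain this from the *homomorphism problem*, which asks for all algebra homomorphisms $A(G)\to B(H)$. The best previous results are as follows.

- Following Beurling and Helson [BH], Cohen [Co] solved the problem for abelian groups. Host [Ho] extended the solution to virtually abelian $G$.
- Ilie and Spronk [IS] described the completely bounded homomorphisms for amenable $G$; see also Daws [D].
- Pham [P] described the contractive homomorphisms.
- Walter [W] showed that an isometric isomorphism $A(G)\cong A(H)$ forces $G\cong H$. Kuznetsova and Roydor [KR] allowed distortion below $1+\varepsilon_0$.

Spronk [S, Conjecture 4.8] conjectured that, for amenable $G$, every homomorphism is assembled from affine and anti-affine maps. The general problem is recorded as open in [SST].

A *±homomorphism* is a continuous homomorphism or anti-homomorphism. A map on a coset $hN$ is *±affine* if it has the form $hn\mapsto g\theta(n)$ with $\theta$ a ±homomorphism. It is *affine* if $\theta$ is a homomorphism. These notions do not depend on the base point.

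**Theorem A.** *Let $G,H$ be locally compact groups with $H$ connected. The nonzero algebra homomorphisms $A(G)\to B(H)$ are exactly the maps $u\mapsto u\circ\phi$ with $\phi:H\to G$ ±affine. In particular, all of them are contractive.*

**Theorem B.** *Let $G,H$ be any locally compact groups. Let $\Phi:A(G)\to A(H)$ be an algebra isomorphism, so that $\Phi u=u\circ\phi$ for a homeomorphism $\phi:H\to G$. Then every point of $H$ lies in an open coset on which $\phi$ is ±affine.*

**Corollary C.**

1. *If $A(G)\cong A(H)$ as algebras, then $G$ and $H$ have topologically isomorphic open subgroups.*
2. *If $H$ is connected, then $A(G)\cong A(H)$ if and only if $G\cong H$.*
3. *If $H/H_e$ is compact, the isomorphisms $A(G)\to A(H)$ correspond exactly to the homeomorphisms $H\to G$ that are ±affine on each coset of some open subgroup of finite index.*

Applied to each component, Theorem A proves Spronk's conjecture, without amenability, whenever $H$ has finitely many components. Corollary C(3) proves it for isomorphisms when the groups are almost connected, in particular compact. We do not settle the conjecture in the remaining cases. Passing to subgroups in (1) is unavoidable, since finite groups of equal order have isomorphic Fourier algebras.

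For Theorem A, we examine a Lie group at distance $\varepsilon$ and frequency $\varepsilon^{-2}$. Plane waves still have bounded norm at this scale, which yields regularity of $\phi$. In the limit, the Lie bracket appears as a Planck constant, which $\phi$ must preserve up to sign. For Theorem B, we also test $\Phi$ on Gaussian matrix coefficients of compact groups.

## 2. Preliminaries

We use the standard theory of $A(G)$ and $B(G)$ from [KL]. The left regular representation is denoted by $\lambda$. Every homomorphism $\Phi:A(G)\to B(H)$ is bounded. It is *induced* by a continuous map $\phi:Y\to G$ on an open set $Y\subset H$, meaning that $\Phi u=u\circ\phi$ on $Y$ and $\Phi u=0$ elsewhere. For a discrete group $\Gamma$, closed balls of $B(\Gamma)$ are closed under pointwise limits.

For $U\subset H$, call a continuous map $\phi:U\to G$ *$C$-admissible* if, for every $u\in A(G)$, the function $u\circ\phi$ extends to an element of $B(H)$ of norm at most $C\|u\|$. This property is preserved by:

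- restriction, translations, and precomposition with ±homomorphisms;
- replacing $\phi$ by $\check\phi=\phi(\cdot)^{-1}$;
- replacing $G$ by a closed subgroup containing the range, by Herz's restriction theorem;
- passing to a quotient of $G$ by a compact normal subgroup.

A *piece* is a set $S=T\setminus(T_1\cup\dots\cup T_r)$, where $T$ is a coset and the $T_j\subset T$ are cosets of infinite index. By Neumann's lemma [N], no coset is a finite union of subcosets of infinite index. Applying this to the sets $T_j$ and $T_jx^{-1}$, for $x\in T^{-1}T$, gives
$$S^{-1}S=T^{-1}T.\tag{1}$$

We quote four results.

**(Q1)** [Ho] If $\Gamma$ is discrete and $1_E\in B(\Gamma)$, then $E$ is a finite union of pieces.

**(Q2)** [Co, Ho] Suppose $G$ is virtually abelian and $\phi:Y\to G$ induces a homomorphism $A(G)\to B(H)$. Then $Y$ is a finite union of pieces formed from open cosets. On each piece, $\phi$ agrees with an affine map defined on its coset $T$. Also, a compact group is virtually abelian exactly when the degrees of its irreducible representations are bounded [M].

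**(Q3)** (Gleason–Yamabe and Iwasawa; see [HM].) The group $G_e$ is the projective limit of its Lie quotients by compact normal subgroups. Every $H$ has a compact subgroup $K$ and a continuous homomorphism $\iota:L\to H$ from a connected, simply connected Lie group such that
$$q:K\times L\to H,\qquad q(k,l)=k\iota(l),$$
is an open homomorphism with discrete kernel. Every compact connected group is a quotient of a product of a compact connected abelian group and simply connected compact Lie groups.

**(Q4)** (The little Grothendieck inequality of Pisier and Haagerup [Ha].) If $T$ is a bounded operator from a C\*-algebra to a Hilbert space, there are states $f_1,f_2$ such that
$$\|Tx\|^2\le\|T\|^2\big(f_1(x^*x)+f_2(xx^*)\big).$$

**Lemma 1.** *Let $\phi$ induce a homomorphism $A(G)\to B(H)$, and let $Z\subset G$ be a compact coset. If $\phi^{-1}(Z)$ is compact, it is a finite union of compact cosets.*

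*Proof.* We may assume that $Z$ is a subgroup. As $W$ shrinks to $e$, the normalized coefficients of $1_{ZW}$ converge pointwise to $1_Z$. By (Q1), applied to $H$ made discrete, $\phi^{-1}(Z)$ is a finite union of pieces $S=T\setminus\bigcup T_j$.

By (1), $\overline T$ is compact. If $S$ missed a nonempty open subset of $\overline T$, finitely many translates of $\bigcup T_j$ would cover $T$, contrary to Neumann's lemma. Thus $\overline S=\overline T$. ∎

## 3. Lie groups

Write $\Delta_hf(t)=f(t+h)+f(t-h)-2f(t)$. We first need a uniform version of the Beurling–Helson theorem.

**Lemma 2.** *For every $C$ there is an integer $\kappa\ge1$ with the following property. Let $f:[-\kappa,\kappa]\to\mathbb R$ be continuous. Suppose that, for all $|s|\le1$, the function $e^{isf}$ extends to an element of $B(\mathbb R)$ of norm at most $C$. Then $|\Delta_1f(0)|\le\kappa$.*

*Proof.* Otherwise there are such functions $f_n$ on $[-2n,2n]$ with $|\Delta_1f_n(0)|\ge n$.

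*Rescaling.* Start with $(t,h)=(0,1)$. Whenever possible, replace $(t,h)$ by a pair $(t',h')$ satisfying
$$0<h'\le h/2,\qquad |t'-t|\le nh,\qquad |\Delta_{h'}f_n(t')|\ge n.$$
The inequality $|t|+2nh\le2n$ persists, and uniform continuity makes the process stop. For the final pair, put $g_n(x)=n^{-1}f_n(t+hx)-\ell_n(x)$, where $\ell_n$ is affine and $g_n(0)=g_n(1)=0$. Then
$$|\Delta_1g_n(0)|\ge1,\qquad |\Delta_rg_n(x)|\le1\quad(0<r\le\tfrac12,\ |x|\le n).$$
For $|s|\le n$, the function $e^{isg_n}$ has an extension of norm at most $C$.

Take a maximum point $x$ of $|g_n|$ on $[0,1]$ and use $r=\min(x,1-x)$. This gives $|g_n|\le1$ on $[0,1]$. Using $r=1/2$ repeatedly shows that $(g_n)$ is locally uniformly bounded.

*Equicontinuity.* Suppose that, along a subsequence, $x_n,y_n\to x$ while $g_n(x_n)$ and $g_n(y_n)$ have different limits. Let $\Gamma$ be the discrete group of real null sequences. Fix a free ultrafilter $\mathcal U$ and set
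$$g(z)=\lim_{\mathcal U}g_n(x+z_n),\qquad z\in\Gamma.$$
This function is bounded. By the intermediate value theorem, its range contains an interval.

On the other hand, $\|e^{isg}\|_{B(\Gamma)}\le C$ for every real $s$. Integrating in $s$ shows that $g$ induces a homomorphism $A(\mathbb R)\to B(\Gamma)$. By (Q2), $g$ is affine on each of finitely many pieces. By (1), a real affine function bounded on a piece is constant. So $g$ has finite range, a contradiction.

A subsequence of $(g_n)$ therefore converges locally uniformly. In the same way, its limit $g$ induces a homomorphism $A(\mathbb R)\to B(\mathbb R)$. By (Q2), $g$ is affine, which contradicts $|\Delta_1g(0)|\ge1$. ∎

For the rest of this section, $G,H$ are Lie groups with Euclidean norms on their Lie algebras $\mathfrak g,\mathfrak h$, and $n=\dim G$. We normalize Haar measure to have density $1$ at the origin in exponential coordinates.

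**Lemma 3.** *There are $\varepsilon_0,C_0>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$ and $\xi\in\mathfrak g^*$ satisfies $|\xi|\le\varepsilon^{-2}$, then some $u\in A(G)$ with $\|u\|\le C_0$ satisfies*
$$u(\exp X)=e^{i\xi(X)}\qquad(|X|\le\varepsilon).$$

*Proof.* Fix $0\le\chi\in C_c^\infty(\mathfrak g)$ equal to $1$ on the unit ball. Define functions supported near $e$ by
$$u(\exp X)=e^{i\xi(X)}\chi(X/\varepsilon),\qquad \psi(\exp X)=c_\varepsilon\chi(X/\varepsilon),$$
where $\int\psi=1$. Thus $c_\varepsilon=O(\varepsilon^{-n})$. With $R(x,y)=u(xy^{-1})\psi(y)$, we have $u(g)=\int R(gy,y)\,dy$. Hence $\|u\|$ is at most the norm of $R$ in the projective tensor product $L^2(G)\hat\otimes L^2(G)$.

We have $\log(\exp\varepsilon X\exp(-\varepsilon Y))=\varepsilon(X-Y)+\varepsilon^2r(\varepsilon,X,Y)$ with $r$ smooth. Since $|\varepsilon^2\xi|\le1$,
$$R(\exp\varepsilon X,\exp\varepsilon Y)=c_\varepsilon e^{i\varepsilon\xi(X)}e^{-i\varepsilon\xi(Y)}F(X,Y),$$
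where $F$ is supported in a fixed compact set and bounded in each $C^k$, uniformly in $\varepsilon,\xi$. Expanding $F$ in a Fourier series on a fixed cube bounds the projective norm by $O(c_\varepsilon\varepsilon^{n/2}\varepsilon^{n/2})=O(1)$. ∎

Let $\omega$ be an alternating form on a finite-dimensional real vector space $V$. An *$\omega$-representation* is a strongly continuous unitary-valued map satisfying
$$W(X)W(Y)=e^{i\omega(X,Y)/2}W(X+Y).$$
The norm $\|F\|_\omega=\sup_W\|\int F(X)W(X)\,dX\|$ is the largest C\*-seminorm on the twisted convolution algebra $L^1(V,\omega)$.

Let $\mathcal B_C(V,\omega)$ consist of the coefficients $\langle W(\cdot)f,f'\rangle$ with $\|f\|\|f'\|\le C$. As for ordinary representations, a bounded continuous function $w$ belongs to this set exactly when $|\int Fw|\le C\|F\|_\omega$ for all $F\in C_c(V)$. These sets are stable under locally uniform limits and under pullback by linear maps.

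For $\xi\in\mathfrak g^*$, the formula
$$W_\xi(Y)f(X)=e^{i\xi([Y,X])/2}f(X-Y)$$
defines a $\xi([\cdot,\cdot])$-representation on $L^2(\mathfrak g)$. For $f\in C_c(\mathfrak g)$, define a function supported near $e$ by
$$f_\varepsilon(\exp\varepsilon X)=\varepsilon^{-n/2}e^{-i\xi(X)/\varepsilon}f(X).$$
Then $\|f_\varepsilon\|_2\to\|f\|_2$. The Campbell–Hausdorff formula gives, locally uniformly in $Y$,
$$e^{-i\xi(Y)/\varepsilon}\langle\lambda(\exp\varepsilon Y)f_\varepsilon,f'_\varepsilon\rangle\longrightarrow\langle W_\xi(Y)f,f'\rangle.\tag{2}$$

**Lemma 4.** *Let $\phi$ be $C$-admissible near $e\in H$, and suppose that*
$$\log\phi(\exp X)=DX+Q(X)+o(|X|^2),$$
*with $D$ linear and $Q$ homogeneous quadratic. Then $Q=0$, and $D$ or $-D$ is a Lie algebra homomorphism.*

*Proof.* Fix $\xi\in\mathfrak g^*$ and put $\omega(X,Y)=\xi(D[X,Y])$. We claim that, for unit vectors $f,f'$,
$$w(X):=e^{i\xi(Q(X))}\langle W_\xi(DX)f,f'\rangle\quad\text{belongs to }\mathcal B_C(\mathfrak h,\omega).\tag{3}$$
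We may assume $f,f'\in C_c(\mathfrak g)$. By admissibility and (2), there are $v_\varepsilon\in B(H)$ with $\limsup\|v_\varepsilon\|\le C$ such that $e^{-i\xi(DX)/\varepsilon}v_\varepsilon(\exp\varepsilon X)\to w(X)$ locally uniformly.

For $F\in C_c(\mathfrak h)$, let $\mu_\varepsilon(F)$ be the image of the measure $F(X)e^{-i\xi(DX)/\varepsilon}dX$ under $X\mapsto\exp\varepsilon X$. This assignment preserves involutions. In a convolution, make the change of variables
$$Y\mapsto\varepsilon^{-1}\log(\exp\varepsilon X\exp\varepsilon Y)=X+Y+\tfrac\varepsilon2[X,Y]+O(\varepsilon^2).$$
It shows that $\mu_\varepsilon(F)*\mu_\varepsilon(F')-\mu_\varepsilon(F*_\omega F')\to0$ in total variation. Consequently $\limsup_\varepsilon\|\mu_\varepsilon(F)\|_{C^*(H)}$ is a C\*-seminorm bounded by $\|F\|_1$, and hence by $\|F\|_\omega$. Since $\int Fw=\lim\int v_\varepsilon\,d\mu_\varepsilon(F)$, this proves (3).

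Every nonzero unitary representation of $\mathbb R^k$ has a character as a locally uniform limit of coefficients of unit vectors. Restricting (3) to a line therefore gives $e^{i\xi(Q(X))t^2+ict}\in B(\mathbb R)$ for some $c$. This function must be uniformly continuous, so $\xi(Q(X))=0$. Thus $Q=0$.

Now fix $X,Y\in\mathfrak h$ and put $a=\xi(D[X,Y])$ and $b=\xi([DX,DY])$. We show that $a^2=b^2$.

Let $\omega_c$ be $c$ times the determinant form on $\mathbb R^2$. For $c\ne0$, the Stone–von Neumann theorem says that every $\omega_c$-representation is a multiple of
$$S_c(x,y)f(t)=e^{-icy(t-x/2)}f(t-x),\qquad f\in L^2(\mathbb R).$$
Its coefficients vanish at infinity. Pull (3) back by $(x,y)\mapsto xX+yY$. If $b=0$, then $\mathcal B_C(\mathbb R^2,\omega_a)$ contains a character, so $a=0$.

Suppose that $b\ne0$ and $a^2\ne b^2$. By (3),
$$\Big|\int F\,\langle S_b(\cdot)f,f'\rangle\Big|\le C\|F\|_{\omega_a}\|f\|_2\|f'\|_2\qquad(F\in L^1(\mathbb R^2)).\tag{4}$$
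Let $p(t)=e^{-t^2}$ and $\hat p(y)=\int e^{-iyt}p(t)\,dt$. Take
$$f(t)=\delta^{-1}p(t/\delta),\quad f'(t)=p(\delta t),\quad F(x,y)=e^{ibxy/2}p(\delta x)p(\delta y).$$
Then $\|f\|_2\|f'\|_2=O(\delta^{-1})$, and
$$\langle S_b(x,y)f,f'\rangle=e^{-ibxy/2}\int e^{-ib\delta ys}p(s)p(\delta x+\delta^2s)\,ds.$$
As $\delta\to0$, the left side of (4) is therefore asymptotic to a positive multiple of $\delta^{-2}$.

If $a\ne0$, the operator $\int FS_a$ has kernel
$$p(\delta(t-s))\,\delta^{-1}\hat p\Big(\frac{(a-b)t+(a+b)s}{2\delta}\Big).$$
Schur's test gives $\|F\|_{\omega_a}\le2\|\hat p\|_1|a^2-b^2|^{-1/2}$. If $a=0$, then $\|F\|_{\omega_0}=\|\hat F\|_\infty$, and integrating first in $y$ gives the same bound. Thus the right side of (4) is $O(\delta^{-1})$, a contradiction.

Hence $(a-b)(a+b)$ vanishes as a polynomial in $(\xi,X,Y)$. One of the two factors must vanish identically. ∎

**Proposition 5.** *Let $U\subset H$ be open and let $\phi:U\to G$ be admissible. For every $h\in U$, the map $x\mapsto\phi(h)^{-1}\phi(hx)$ is a local homomorphism or a local anti-homomorphism near $e$. In particular, $\phi$ is real analytic.*

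*Proof.* *Curves.* First consider an admissible curve $\gamma:I\to G$. Shrink $I$ so that $X(t,s)=\log(\gamma(t)^{-1}\gamma(t+s))$ is defined and has norm at most $\varepsilon_0$. Let $\kappa$ be given by Lemma 2 for the constant $CC_0$.

Suppose $[t-\kappa h,t+\kappa h]\subset I$, and put $\varepsilon=\max_{|s|\le\kappa h}|X(t,s)|$. If $\varepsilon>0$, Lemma 3 shows that Lemma 2 applies to $s\mapsto\varepsilon^{-2}\ell(X(t,hs))$ for each unit functional $\ell$. Therefore
$$|X(t,h)+X(t,-h)|\le\kappa\varepsilon^2.$$
Writing $x(t)$ for $\gamma(t)$ in a fixed chart, and shrinking $I$ again, we obtain
$$|\Delta_hx(t)|\le M\max_{|s|\le\kappa h}|x(t+s)-x(t)|^2.\tag{5}$$

Fix $t_0\in I$ and a small $h_0$. Put $h_k=2^{-k}h_0$, and let $J_k$ be the interval with centre $t_0$ and radius $h_0+\kappa h_k$. Define
$$\sigma_k=\sup\{|x(t)-x(s)|:s,t\in J_k,\ |t-s|\le h_k\}.$$
The identity $2(x(t+h)-x(t))=x(t+h)-x(t-h)+\Delta_hx(t)$ and (5) give
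$$2\sigma_{k+1}\le\sigma_k(1+M\kappa^2\sigma_k).$$
For small $h_0$, this first yields $\sigma_k\le(3/4)^k\sigma_0$. It then shows that $2^k\sigma_k$ is bounded. Thus $x$ is locally Lipschitz.

Now (5) gives $\Delta_hx=O(h^2)$ locally uniformly, so $x'$ is locally Lipschitz. At almost every $t$, we therefore have $X(t,s)=sV+s^2Q+o(s^2)$, where $2Q$ is the derivative at $t$ of the left logarithmic derivative $\gamma^{-1}\gamma'$. Lemma 4 gives $Q=0$. The locally Lipschitz function $\gamma^{-1}\gamma'$ is thus constant, and $\gamma(t)=g\exp(tV)$.

*The general case.* Translate so that $h=e$ and $\phi(e)=e$. By the case of curves, $\phi(\exp X)=\exp DX$ near $0$, with $D$ continuous and homogeneous. Also, near $e$, the map $\phi$ preserves the midpoint operation
$$(a,b)\mapsto a\exp\big(\tfrac12\log(a^{-1}b)\big).$$
The midpoint of $\exp tX$ and $\exp tY$ has logarithm $t(X+Y)/2+O(t^2)$. Letting $t\to0$ gives $D(X+Y)=DX+DY$. Lemma 4 finishes the proof. ∎

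## 4. Proof of Theorem A

Clearly ±affine maps induce contractive homomorphisms. Conversely, let $\Phi\ne0$ be induced by $\phi:Y\to G$. Translate so that $e\in Y$ and $\phi(e)=e$.

Suppose first that $H$ is a simply connected Lie group. Let $Y_0$ be the component of $Y$ containing $e$. Then $\phi(Y_0)\subset G_e$, and the induced map $Y_0\to G_e/N$ is admissible for each Lie quotient in (Q3). By Proposition 5 and analytic continuation, it is the restriction of a unique ±homomorphism $\theta_N:H\to G_e/N$.

These maps are compatible, and one of the two types occurs cofinally. They therefore define a ±homomorphism $\theta:H\to G_e$ that agrees with $\phi$ on $Y_0$. On $\overline{Y_0}$ we have $\Phi u=u\circ\theta$ for all $u$, so $\overline{Y_0}\subset Y$. Thus $Y_0$ is closed and open, and equals $H$.

Now let $H$ be any connected group. In (Q3), the map $q$ is onto. The normal subgroup $q(K_e\times L)$ is dense, because the quotient by its closure is both connected and profinite. In a compact connected abelian group, the one-parameter subgroups have dense union. It follows from (Q3) that $H$ has a dense subgroup $H'$ that is a directed union of continuous homomorphic images of connected, simply connected Lie groups.

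By the first case, $H'\subset Y$, and $\phi$ is a ±homomorphism on each of these images. Again one type occurs cofinally, so $\phi|_{H'}$ is a ±homomorphism. Since $G$ is complete, it extends to a ±homomorphism $\theta$ on $H$. By continuity, $\Phi u=u\circ\theta$. ∎

## 5. Compact groups

In this section all groups are compact, and $m$ denotes normalized Haar measure. Every clopen set is a finite union of open cosets. A homeomorphism $\phi:U\to V$ between clopen sets $U\subset H$ and $V\subset G$ is *bi-admissible* if $\phi$ and $\phi^{-1}$ are $C$-admissible for some $C$. Both maps then induce homomorphisms. Our goal is the following.

**Proposition 6.** *A bi-admissible map $\phi:H\to V\subset G$ is ±affine on an open coset around every point.*

For operators on $L^2(H)$, we write $\|\cdot\|_p$ for the Schatten norm. Thus $\|\lambda(f)\|_1=\|f\|_{A(H)}$ and $\|\lambda(f)\|_2=\|f\|_2$.

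For an irreducible representation $\pi$ of degree $d=d_\pi$, let $\chi_\pi$ be its character and put $\tau_\pi=\chi_\pi/d$. Define the random function
$$u_\pi(g)=\langle\pi(g)\zeta,\eta\rangle,$$
where $\zeta,\eta$ are independent standard complex Gaussian vectors. Then
$$\|u_\pi\|_A=|\zeta||\eta|,\qquad \mathbb E\,u_\pi(g)\overline{u_\pi(h)}=\chi_\pi(gh^{-1}).$$

For every identity neighbourhood $O$ there is a continuous central positive definite function $k_O$ supported in $O$, with $k_O(e)=1$. Any normalized continuous central positive definite function is a countable convex combination of the $\tau_\pi$.

We will also use the following observation.

**Saturation.** *Suppose a closed subset $E$ of a compact group $\Gamma$ is defined, on each coset of $\Gamma_e$, by the vanishing of trigonometric polynomials. Then $E$ differs by a null set from a closed union of cosets of $\Gamma_e$.*

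Indeed, a nonzero trigonometric polynomial on $\Gamma_e$ is an analytic function on a connected Lie quotient, so its zero set is null. Now integrate over the cosets. By Theorem A, the observation applies to equations between words in the variables and their images under admissible maps.

### 5.1. Three lemmas

For $\phi:U\to V$, consider the triples in $U^3$ with $ab^{-1}c\in U$. Put
$$\Omega_+(\phi)=\{(a,b,c):\phi(ab^{-1}c)=\phi(a)\phi(b)^{-1}\phi(c)\},\qquad \Omega(\phi)=\Omega_+(\phi)\cup\Omega_+(\check\phi).$$
The next proof uses the self-correction idea of Blum, Luby and Rubinfeld [BLR].

**Lemma 7.** *If $\phi$ is bi-admissible and $\Omega(\phi)$ has positive Haar measure, then $\phi$ agrees on a set of positive measure with a ±affine homeomorphism between open cosets.*

*Proof.* We may assume that $\Omega_+(\phi)$ has positive measure. By saturation and approximation by clopen sets, it has density greater than $9/10$ in a coset of $N^3$. Here $N$ is an open normal subgroup, chosen with $UN=U$. Fix a suitable middle coordinate $b$. For appropriate $a_0,h$, the functions
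$$f_1(x)=\phi(a_0xb)\phi(b)^{-1},\qquad f_2(y)=\phi(yh),\qquad f(z)=\phi(a_0zh)$$
satisfy $f(xy)=f_1(x)f_2(y)$ for more than $9/10$ of the pairs in $N^2$.

For each $t\in N$, it follows that $f_1(xt)f_2(y)=f_1(x)f_2(ty)$ with probability greater than $4/5$. Hence there is a unique $\theta(t)$ such that
$$f_2(ty)=\theta(t)f_2(y)\quad\text{for more than }4/5\text{ of the }y\in N.$$
Intersecting three such events gives $\theta(st)=\theta(s)\theta(t)$. Since $f_2$ is uniformly continuous and injective, $\theta$ is continuous and injective.

By Fubini's theorem, for some $y$ we have $\phi(tyh)=\theta(t)\phi(yh)$ on a set of $t$ of positive measure. The preimage of the compact coset $\theta(N)\phi(yh)$ thus has positive measure. By Lemma 1, this preimage has interior. Hence $\theta(N)$ is open. ∎

**Lemma 8.** *Let $(E_j)$ be disjoint nonempty clopen subsets of $H$ such that $\|\sum c_j1_{E_j}\|_A\le C\|c\|_2$ for all finitely supported $c$. Put $e_j=\lambda(1_{E_j})$ and $R=128C^2$.*

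*(a) The numbers $m(E_j)$ lie in a union of at most $32C^2$ intervals $[s,Rs]$ with $s>0$. In particular, the family is finite.*

*(b) For each $t>0$ there is a projection $P\in VN(H)$ such that*
$$\Big\|P\Big(\sum c_je_j\Big)P\Big\|_2^2\le2C^2t\|c\|_2^2,$$
*and $\|Pe_jP\|_2^2\ge m(E_j)/2$ whenever $8m(E_j)\le t$.*

*Proof.* Apply (Q4) to the operator $T:C^*(H)\to\ell^2$ given by $Tx=(\operatorname{Tr}(xe_j^*))_j$. We obtain a positive $\rho\in VN(H)$ with $\operatorname{Tr}\rho=2$ and
$$\|Tx\|^2\le C^2\operatorname{Tr}\big(\rho(x^*x+xx^*)\big).\tag{6}$$
Let $P=1_{[0,t]}(\rho)$. For $x=PxP$, the right side is at most $2C^2t\|x\|_2^2$. Duality gives the first assertion of (b).

If $s=m(E_j)$, then $\|e_j\|\le s$ and $\|e_j\|_2^2=s$. Since $\operatorname{Tr}(1-P)\le2/t$, we get $\|e_j-Pe_jP\|_2^2\le4s^2/t$. This proves the rest of (b).

Take $t=8s$ and $x=Pe_jP$ in (6). The left side is at least $s^2/4$. The operator $x^*x+xx^*$ is supported by $P$, has norm at most $2s^2$, and has trace at most $2s$. Eigenvalues of $\rho$ up to $s/(16C^2)$ contribute at most $s^2/8$ to the right side. Therefore
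$$\operatorname{Tr}\big(\rho\,1_{(s/(16C^2),\,8s]}(\rho)\big)\ge\frac1{16C^2}.$$
At most $32C^2$ of these intervals can be pairwise disjoint. Two of them are disjoint when their values of $s$ have ratio at least $R$. This proves (a). ∎

The next lemma is a noncommutative form of the additive-quadruple estimates used in work on the Beurling–Helson theorem; compare [L, Sa].

Let $\psi:H\to G$ be continuous. Let $Y\subset H$ have measure $y>0$, and put $\mu=y^{-1}m|_Y$. Let $\nu$ be the restriction of $\mu^3$ to the triples with $ab^{-1}c\in Y$. Write $g_1,g_2,g_3,g_4$ for the images under $\psi$ of $a,b,c,ab^{-1}c$. Set
$$z_+=g_1g_2^{-1}g_3g_4^{-1},\qquad z_-=g_3g_2^{-1}g_1g_4^{-1},$$
$$\mathcal E(\pi)=\int\big(\tau_\pi(z_+)+\tau_\pi(z_-)\big)\,d\nu,\qquad w_\pi=\lambda\big(1_Y\,(u_\pi\circ\psi)\big).$$

**Lemma 9.** *We always have $\mathcal E(\pi)\ge0$. Suppose that $\psi_*\mu\le Mm$ and that a random operator $v$ satisfies*
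$$\mathbb E\|v\|_1\le Md,\qquad \mathbb E\|v\|_2^2\le Myd,\qquad |\mathbb E\operatorname{Tr}(vw_\pi^*)|\ge yd/4.$$
*Then $\mathcal E(\pi)\ge\delta(M)>0$, where $\delta(M)$ depends only on $M$.*

*Proof.* Put $t_{ij}=\lambda(1_Y(\pi_{ij}\circ\psi))$. Expanding the traces gives
$$y^3d\,\mathcal E(\pi)=\|[t_{ij}]\|_4^4+\|[t_{ji}]\|_4^4\ge0.$$
Since $w_\pi=(\eta^*\otimes1)[t_{ij}](\zeta\otimes1)$ and $\mathbb E|\zeta|^4\le2d^2$, it follows that
$$y^{-3}\mathbb E\|w_\pi\|_4^4\le4d^5\mathcal E(\pi).\tag{7}$$

The left side of (7) is the $\nu$-integral of $\mathbb E\,u_\pi(g_1)\overline{u_\pi(g_2)}u_\pi(g_3)\overline{u_\pi(g_4)}$. By Wick's formula, this expectation equals
$$\chi_\pi(z_+)+\chi_\pi(z_-)+\chi_\pi(g_1g_2^{-1})\chi_\pi(g_3g_4^{-1})+\chi_\pi(g_1g_4^{-1})\chi_\pi(g_3g_2^{-1}).$$
Under $\nu$, each pair of the $g_i$ has distribution bounded by $M^2(m\times m)$. Cauchy–Schwarz and $\|\chi_\pi\|_2=1$ therefore give
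$$y^{-3}\mathbb E\|w_\pi\|_4^4\le d\,\mathcal E(\pi)+2M^2.\tag{8}$$

Finally, Hölder's inequality for the trace $\mathbb E\operatorname{Tr}$ gives
$$(yd/4)^4\le\mathbb E\|w_\pi\|_4^4\cdot(\mathbb E\|v\|_1)^2\cdot\mathbb E\|v\|_2^2.$$
Thus the left side of (7) is at least $\delta_0d$, where $\delta_0=1/(256M^3)$. By (7) and (8),
$$\mathcal E(\pi)\ge\max\Big(\frac{\delta_0}{4d^4},\ \delta_0-\frac{2M^2}{d}\Big).$$
This has a positive lower bound independent of $d$. ∎

### 5.2. An affine part of positive measure

**Lemma 10.** *Every bi-admissible map $\phi:H\to V\subset G$ agrees on a set of positive measure with a ±affine homeomorphism between open cosets.*

*Proof.* *The profinite case.* We do not yet know any relation between the Haar measures of the two groups. Fix an open normal subgroup $N$ of $G$. Put $F=G/N$, and let $\psi:H\to F$ be induced by $\phi$.

Since $\|c\|_{A(F)}\le\|c\|_{\ell^2}$, Lemma 8 applies to the nonempty fibres $E_g$ of $\psi$. There are at least $m(V)|F|$ of them. Hence there are $S\subset F$ and $s>0$ such that
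$$|S|\ge\frac{m(V)|F|}{32C^2},\qquad s\le m(E_g)\le Rs\quad(g\in S).$$
Take $Y=\psi^{-1}(S)$, with measure $y$ and normalized measure $\mu_N$. Take $P$ from Lemma 8 with $t=8Rs$, and put $v_\pi=P\lambda(u_\pi\circ\psi)P$.

Since $y\ge s|S|$, there is a constant $M$, independent of $N$ and $\pi$, such that
$$\psi_*\mu_N\le Mm,\qquad \mathbb E\|v_\pi\|_1\le Md_\pi,\qquad \mathbb E\|v_\pi\|_2^2\le2C^2t|F|d_\pi\le Myd_\pi.$$
Put $c_\pi=\mathbb E\operatorname{Tr}(v_\pi w_\pi^*)/(yd_\pi)$. Cauchy–Schwarz gives $|c_\pi|\le\sqrt M$, while character orthogonality gives
$$\sum_{\pi\in\hat F}\frac{d_\pi^2}{|F|}c_\pi=\frac1y\sum_{g\in S}\|Pe_gP\|_2^2\ge\frac12.$$
Hence $|c_\pi|\ge1/4$ on a set of Plancherel probability at least $1/(4\sqrt M)$. Averaging Lemma 9 over $\hat F$ yields $\mu_N^3(\Omega_N)\ge\delta$, with $\delta>0$ independent of $N$. Here $\Omega_N$ is the clopen set on which one of the two equations defining $\Omega(\phi)$ holds modulo $N$.

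Let $\mu$ be a weak\* cluster point of $(\mu_N)$ as $N$ shrinks. Then $\phi_*\mu\le Mm$. The sets $\Omega_N$ decrease to $\Omega(\phi)$, so $\mu^3(\Omega(\phi))\ge\delta$ by regularity.

The map $\phi^3$ sends $\Omega_+(\phi)$ into $\Omega(\phi^{-1})$. It does the same to $\Omega_+(\check\phi)$ after the order of the coordinates is reversed. Thus $\Omega(\phi^{-1})$ has positive Haar measure, and Lemma 7 applies to $\phi^{-1}$. A ±affine homeomorphism between open cosets multiplies Haar measure by a constant. The conclusion for $\phi$ follows.

*The general case.* Since $\phi$ maps components onto components, it induces a bi-admissible map $\bar\phi$ from $H/H_e$ into $G/G_e$. By the first case, there is a closed set $\bar Y$ of positive measure such that $\bar\phi_*(m|_{\bar Y})$ is bounded by a multiple of Haar measure. By Theorem A, $\phi$ preserves the normalized Haar measures on components. If $Y\subset H$ is the preimage of $\bar Y$, we therefore have $\phi_*\mu\le Mm$ for some $M$.

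Take $v=\lambda(u_\pi\circ\phi)$. Then
$$\mathbb E\|v\|_1\le Cd,\qquad \mathbb E\|v\|_2^2=d,\qquad \mathbb E\operatorname{Tr}(vw_\pi^*)=yd.$$
After enlarging $M$, Lemma 9 gives $\mathcal E(\pi)\ge\delta(M)$ for every $\pi$. Hence $\int(k_O(z_+)+k_O(z_-))\,d\nu\ge\delta(M)$ for every $O$. Shrinking $O$ shows that $\Omega(\phi)$ has positive measure. Apply Lemma 7. ∎

### 5.3. From positive measure to open sets

**Lemma 11.** *Suppose $G$ has irreducible representations of unbounded degree. Let $H\le G$ be open, and let $\psi:H\to G$ be $C$-admissible. For $a\in G$, let $E_a$ be the interior of $\{h:\psi(h)=ah\}$. Then $E_a$ is clopen and has full measure in that set. Moreover, for finitely supported $c$,*
$$\Big\|\sum_ac_a1_{E_a}\Big\|_{A(H)}\le C\|c\|_2.$$
*The same holds with $ha$ in place of $ah$.*

*Proof.* Put $f(h)=c_{\psi(h)h^{-1}}$. We show that
$$\Big|\int_Hxf\Big|\le C\|c\|_2\|\lambda(x)\|\tag{9}$$
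for every locally constant function $x$. Choose an open normal subgroup $N$ of $G$, contained in $H$, on whose cosets $x$ is constant. Put $r=[G:N]$.

For an irreducible representation $\pi$ of $G$, let
$$S_\zeta=\int_N\pi(n)\zeta\zeta^*\pi(n)^*\,dn.$$
This is the Hilbert–Schmidt projection of $\zeta\zeta^*$ onto the commutant $\pi(N)'$. That commutant has dimension $\int_N|\chi_\pi|^2\,dn\le r$. The matrix $\zeta\zeta^*-1$ has mean zero and identity covariance, so $\mathbb E\|S_\zeta-1\|_2^2\le r$.

Each eigenspace of $S_\zeta$ is $N$-invariant and hence has dimension at least $d/r$. In operator norm, we therefore have
$$\mathbb E\|S_\zeta\|\le1+r/\sqrt d.$$

Let $p$ be the projection onto the $N$-fixed vectors of $\pi\otimes\lambda$. The operator $(\pi\otimes\lambda)(\bar x)$ has norm at most $\|\lambda(x)\|$ and is supported on both sides by $p$. Also,
$$\|p(\zeta\otimes1)\|^2=\|p(S_\zeta\otimes1)p\|\le\|S_\zeta\|.$$
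Since $\lambda(\bar xu_\pi)=(\eta^*\otimes1)(\pi\otimes\lambda)(\bar x)(\zeta\otimes1)$, complex conjugation and independence give
$$\big(\mathbb E\|\lambda(x\bar u_\pi)\|^2\big)^{1/2}\le(1+r/\sqrt d)\|\lambda(x)\|.$$

Pair $x\bar u_\pi$ with $u'\circ\psi$, where $u'(g)=\sum_ac_au_\pi(a^{-1}g)$. Admissibility and Cauchy–Schwarz give
$$\Big|\int_Hx(h)\sum_ac_a\tau_\pi(a^{-1}\psi(h)h^{-1})\,dh\Big|
\le C\Big(\sum_{a,b}\bar c_ac_b\tau_\pi(b^{-1}a)\Big)^{1/2}\Big(1+\frac r{\sqrt{d_\pi}}\Big)\|\lambda(x)\|.\tag{10}$$

Take $O$ so small that it contains no $b^{-1}a$ with $a\ne b$ in the support of $c$. For an irreducible $\sigma$, write $k_O\tau_\sigma=\sum t_\pi\tau_\pi$ as a convex combination. Every constituent of $\pi\otimes\sigma$ has degree at least $d_\sigma/d_\pi$. Hence $\sum t_\pi d_\pi^{-1/2}\to0$ as $d_\sigma\to\infty$.

Average (10) with the weights $t_\pi$ and use Cauchy–Schwarz again. The resulting upper bound tends to $C\|c\|_2\|\lambda(x)\|$. Since $|k_O\tau_\sigma|\le1_O$ and $(k_O\tau_\sigma)(e)=1$, the averaged integral tends to $\int xf$ as $O$ shrinks, uniformly in $\sigma$. This proves (9).

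By saturation, $f$ is almost everywhere a function on $H/H_e$. By (9), it agrees almost everywhere with an element of $A(H/H_e)$ of norm at most $C\|c\|_2$. Taking $c$ to be a point mass shows that the closed set $\{h:\psi(h)=ah\}$ agrees almost everywhere with a clopen set. That clopen set must be its interior. The assertions about $E_a$ follow. For the version with $ha$, consider $h\mapsto\psi(h^{-1})^{-1}$. ∎

### 5.4. Proof of Proposition 6

If either group is virtually abelian, apply (Q2) to $\phi$ or $\phi^{-1}$. So assume that both groups have irreducible representations of unbounded degree.

Let $\mathcal R_+$ be the union of the open cosets on which $\phi$ is affine, and define $\mathcal R_-$ in the same way for $\check\phi$. Inside any open coset, Lemma 10 gives a ±affine homeomorphism $\alpha$ between open cosets that agrees with $\phi$ on a set of positive measure. By Lemma 11, applied to a translate of $\phi\circ\alpha^{-1}$, the two maps agree on an open coset.

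Thus $\mathcal R_+\cup\mathcal R_-$ meets every nonempty clopen set. It suffices to show that $\mathcal R_+$ is clopen, since the same argument then applies to $\mathcal R_-$.

For $h\in\mathcal R_+$, the map $n\mapsto\phi(h)^{-1}\phi(hn)$ restricts to an isomorphism between open subgroups. Say that two such isomorphisms have the same *germ* if they agree on an open subgroup.

*Only finitely many germs occur.* Suppose instead that $\theta_j:N_j\to G$, $j\ge1$, have distinct germs and satisfy
$$\phi(hn)=\phi(h)\theta_j(n)\qquad(h\in h_jN_j,\ n\in N_j).$$
For $i\ne j$, the maps $\theta_i^{-1}$ and $\theta_j^{-1}$ agree only on a closed subgroup that is not open, and hence is null. Given $r$, we can therefore choose $g$ with $Vg=V$ such that the elements $a_j=\theta_j^{-1}(g)$, $j\le r$, are defined and distinct.

The map $\psi(h)=\phi^{-1}(\phi(h)g)$ is $C^2$-admissible and equals $ha_j$ on $h_jN_j$. The associated sets $E_{a_j}$ of Lemma 11 are disjoint, and $m(E_{a_j})\ge m(N_j)$. They satisfy the hypothesis of Lemma 8 with constant $C^2$, independently of $r$.

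Put $R=128C^4$. Choose integers $r_1<r_2<\cdots$ with $r_{i+1}>R/\min_{j\le r_i}m(N_j)$. Take $r=r_k$, and set $s_i=\min_{j\le r_i}m(E_{a_j})$. Then
$$s_{i+1}\le1/r_{i+1}<s_i/R\qquad(i<k).$$
For $k>32C^4$, this contradicts Lemma 8(a).

*Conclusion.* Represent the finitely many germs by maps $\theta_j$ on a common open subgroup $N$. For each $j$ and each coset $h_0N$, apply Lemma 11 to the map
$$\theta_j(n)\mapsto\phi(h_0n).$$
A point $h_0n$ belongs to $\mathcal R_+$ with germ $\theta_j$ exactly when $\theta_j(n)$ belongs to one of the resulting clopen sets $E_a$. By Lemma 8(a), only finitely many of these sets are nonempty. Hence $\mathcal R_+$ is a finite union of clopen sets. ∎

## 6. Proof of Theorem B and Corollary C

Both $\phi$ and $\phi^{-1}$ are $C$-admissible for some $C$. By translation, it suffices to treat the point $e$, with $\phi(e)=e$. Take $q:K\times L\to H$ from (Q3). We may replace $K$ by any of its open subgroups.

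**Step 1: the compact factor.** By Lemma 1, $\phi(K)$ is a finite union of compact cosets $Z_i$. By the same lemma, each $\phi^{-1}(Z_i)$ is a finite union of compact cosets in $K$. Those that are not open in $K$ are nowhere dense, so the open ones cover $K$.

Shrink $K$ to one containing $e$. Then $\phi(K)$ is an open subset of a compact subgroup $Z_i$. By Herz's theorem, $\phi|_K$ is bi-admissible as a map into this subgroup. By Proposition 6, we may shrink $K$ again so that $\phi|_K$ is a ±homomorphism.

**Step 2: separating the factors.** Fix $X$ in the Lie algebra of $L$, and put $\beta(t)=\iota(\exp tX)$. By Theorem A,
$$\alpha_k(t)=\phi(k)^{-1}\phi(k\beta(t)),\qquad k\in K,$$
is a one-parameter subgroup of $G_e$. We claim that at most $C^2$ distinct ones occur.

Suppose $\alpha_{k_1},\dots,\alpha_{k_r}$ are distinct. In some Lie quotient of $G_e$ they have distinct generators $Y_j$. Choose a covector $\xi$ for which the numbers $\xi(Y_j)$ are distinct. Choose $F_j\in L^1(\mathbb R)$ whose transforms $s\mapsto\int F_j(t)e^{ist}dt$ have disjoint supports, are bounded by $1$, and equal $1$ at $\xi(Y_j)$.

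Let $\mu_j$ and $\nu_j$ be the images of $F_j(t)\,dt$ under $t\mapsto\beta(\varepsilon^2t)$ and $t\mapsto\alpha_{k_j}(\varepsilon^2t)$, respectively. Since $K$ commutes with $\beta$, the spectral theorem gives
$$\Big\|\sum_j\pm\lambda_H(k_j)\lambda_H(\mu_j)\Big\|\le1.$$
Apply $\Phi^*$ and average over the signs. We obtain $\|\lambda_G(\sum_j\nu_j^**\nu_j)\|\le C^2$. By Herz's theorem, this bound passes to the regular representation of the Lie quotient.

For a unit vector $f$ as in (2), we have $\langle\lambda(\exp\varepsilon^2tY_j)f_\varepsilon,f_\varepsilon\rangle\to e^{it\xi(Y_j)}$. Thus $\langle\lambda(\nu_j)f_\varepsilon,f_\varepsilon\rangle\to1$ for each $j$, and $r\le C^2$.

By continuity, $\alpha_k=\alpha_e$ on a clopen neighbourhood of $e$ in $K$, and hence on an open subgroup. Do this for each $X$ in a basis. The ±homomorphism $l\mapsto\phi(k)^{-1}\phi(k\iota(l))$ then has the same differential as $\theta=\phi\circ\iota$ in every Lie quotient, so it equals $\theta$. Repeating the argument for $\check\phi$, we may assume that
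$$\phi(q(k,l))=\phi(k)\theta(l)=\theta(l)\phi(k)\qquad(k\in K,\ l\in L).\tag{11}$$

**Step 3: matching the types.** If $\phi|_K$ and $\theta$ have the same type, (11) shows that $\phi$ is a ±homomorphism on the open subgroup $q(K\times L)$, as required. We can arrange this if $L$ is abelian or $K$ is virtually abelian.

After replacing $\phi$ by $\check\phi$ if necessary, one case remains: $\theta$ is a homomorphism, $\phi|_K$ is an anti-homomorphism, $L$ is nonabelian, and $K$ has irreducible representations of unbounded degree. We show that this case cannot occur.

The map $q'(k,l)=\phi(q(k^{-1},l))$ is an open homomorphism $K\times L\to G$. Its kernel is discrete and meets $K$ trivially. So $q'$ is injective on $K\times W^3$ for some compact symmetric identity neighbourhood $W\subset L$. Choose $v=\langle\lambda_L(\cdot)a,b\rangle$, with $a,b$ supported in $W$, such that $v=1$ near $e$. Regard $a,b,v$ as functions on $K\times L$.

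If $u=\langle\sigma(\cdot)\zeta,\eta\rangle\in A(K\times L)$, then $uv$ is the coefficient of a multiple of the regular representation with vectors
$$x\mapsto a(x)\sigma(x)^{-1}\zeta,\qquad x\mapsto b(x)\sigma(x)^{-1}\eta.$$
These vectors are supported in $K\times W$. Transporting them by $q'$ gives $u'\in A(G)$ with $\|u'\|=O(\|u\|)$ and $u'\circ q'=uv$ on $K\times W^2$. The function $v\cdot(u'\circ\phi\circ q)$ equals $v(l)^2u(k^{-1},l)$. Hence
$$u(k,l)\longmapsto v(l)^2u(k^{-1},l)\tag{12}$$
is bounded on $A(K\times L)$.

This space is the $\ell^1$-sum, over $\pi\in\hat K$, of the blocks $\{\sum\pi_{ij}\otimes u_{ij}\}$. The norm on each block is the norm of $[u_{ij}]$ in the predual of $M_{d_\pi}(VN(L))$. Since $\pi_{ij}(k^{-1})=\bar\pi_{ji}(k)$, the maps
$$[u_{ij}]\mapsto[v^2u_{ji}]$$
are uniformly bounded for arbitrarily large matrix sizes, and hence for all sizes.

It follows that (12) is also bounded with $SU(2)$ in place of $K$. Thus $(s,l)\mapsto(s^{-1},l)$ is admissible near the identity of $SU(2)\times L$. Both factors are nonabelian, so this map is neither a local homomorphism nor a local anti-homomorphism. This contradicts Proposition 5 and proves Theorem B. ∎

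**Proof of Corollary C.** Theorem B gives a topological isomorphism or anti-isomorphism between open subgroups. Composing with inversion if necessary proves (1). If $H$ is connected, so is the homeomorphic group $G$, and neither has a proper open subgroup. This proves (2).

If $H/H_e$ is compact, finitely many of the cosets in Theorem B cover $H$. The intersection of the corresponding subgroups is open and has finite index. Conversely, a homeomorphism as in (3) matches finite partitions of $H$ and $G$ into open cosets. The Fourier algebras split as finite direct sums along these partitions, and each ±affine homeomorphism identifies a pair of summands. ∎
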